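\documentclass[11pt,a4paper,reqno]{amsart}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[shortlabels]{enumitem}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbf{R}}
\newcommand{\C}{\mathbf{C}}
\newcommand{\Z}{\mathbf{Z}}
\newcommand{\Mink}{\mathbf{M}}
\newcommand{\Hyp}{\mathcal{H}}
\newcommand{\M}{\mathcal{M}}
\newcommand{\ep}{\varepsilon}
\newcommand{\ip}[2]{\left\langle #1,#2\right\rangle}
\newcommand{\id}{\mathrm{id}}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{cor}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\title[A Lorentzian Birkhoff--Poritsky Theorem]{A Birkhoff--Poritsky Theorem on the Hyperboloid of One Sheet and in the Minkowski Plane}
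\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Billiards within conics on the hyperboloid of one sheet and in the Minkowski plane are integrable. We prove a converse. Consider a real-analytic oval whose time-like arcs have no centre of curvature in the circumscribed light-like quadrilateral. We show that if its billiard is continuously foliated by invariant curves near the boundary, or satisfies the Poncelet porism there, then the oval is a conic. The curvature hypothesis holds on a $C^2$-open set of ovals containing every ellipse, and involves no symmetry or smallness. The proof continues the invariant curves from the boundary to the foci by solving an obstacle problem in the space of complex lines.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Near the boundary of an elliptical table, the phase space of the billiard is foliated by invariant curves. The conjecture of Birkhoff and Poritsky \cite{Por} asserts that no other convex table has this property. In the Euclidean plane, versions of it were proved for foliations of the whole phase space \cite{Bia}, for tables close to an ellipse \cite{ADK,KS,Kov,Hua}, and for centrally symmetric tables \cite{BM2}. A proof for all smooth tables of positive curvature is given in the recent preprints \cite{OA1,OA2}.

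The integrability of confocal conics does not depend on the signature of the metric, see \cite{V,GKT,KT,DR}. Our starting point is the paper of Gasiorek and Radnovi\'c \cite{GR}, who established integrability and a Poncelet theorem for conics on the hyperboloid of one sheet. As far as we know, a converse in Lorentzian signature has been available only under algebraic hypotheses, such as the existence of a rational first integral \cite{Glu}. The Euclidean theorems do not apply: a Lorentzian oval has four light-like points, where the reflection degenerates, and its complexification need not contain a closed Euclidean curve.

In this paper we prove that \emph{an admissible real-analytic oval on the hyperboloid of one sheet, or in the Minkowski plane, is a conic as soon as its billiard is integrable near the boundary} (Theorem \ref{main}). The foliation is only assumed to be continuous, and the foliated region may be arbitrarily thin. Admissibility is an explicit upper bound for the curvature of the two time-like arcs. It holds in a $C^2$-neighbourhood of every ellipse, but it does not require closeness to one. We have not been able to remove it.

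The light-like points are what makes the proof work. A caustic which runs inside the table along a space-like arc passes outside along the adjacent time-like arcs. We show that this outer part solves an elliptic free boundary problem, whose solutions exist for every admissible oval and depend analytically on a parameter. The outer part also carries a full fundamental domain of the real invariant curve. Therefore the invariant curves cannot break up, and they persist until the caustic collapses onto the foci.

In Section \ref{Ovals} we describe ovals and their foci. In Section \ref{Billiards} we extend the billiard map across the light-like points and state the main theorem. Section \ref{Normal} derives an analytic normal form from the Poncelet property. Its Euclidean counterpart is proved in \cite{OA1,OA2}, and we use the same device: a Newton scheme in which values and first derivatives at the resonances replace small divisor estimates. Section \ref{Obstacle} introduces and solves the obstacle problem. It is a weighted Hele-Shaw flow, compare \cite{HS}. In the flat case the obstacle is the generating function of \cite{BM1} at an imaginary angle, and our use of the real points of complex lines resembles \cite{KO}. In Section \ref{Continuation} we continue the invariant curves and prove the theorem; the last step is in the spirit of \cite{Inn,AB}. Section \ref{Examples} gives a criterion for admissibility and its consequences.

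\section{Ovals on the Hyperboloid of One Sheet}\label{Ovals}

Let $\Hyp$ be the hyperboloid $\ip{x}{x}=1$ in the Minkowski space $\Mink^3$, where $\ip{x}{y}=-x_0y_0+x_1y_1+x_2y_2$. We treat the Minkowski plane $\Mink^2$ at the same time, putting $\kappa=1$ for $\Hyp$ and $\kappa=0$ for $\Mink^2$. Geodesics will be called \emph{lines}. Central projection maps $\Hyp$ onto the exterior of the absolute conic $\ip{x}{x}=0$ in the projective plane, and light-like lines onto the tangents of this conic.

\begin{defn}
An \emph{oval} in $\Mink^2$ is a real-analytic curve $\gamma$ without inflection or flat points which bounds a compact convex domain $\Omega$. An \emph{oval} on $\Hyp$ is the boundary $\gamma$ of a compact domain $\Omega\subset\Hyp$ which lies in an open half-space and projects centrally onto a domain of this kind.
\end{defn}

Let $\gamma(s)$ be a regular analytic parametrization and put $g=\ip{\gamma'}{\gamma'}$. The zeros of $g$ are simple, because the curve is nowhere flat. There are four of them; on $\Hyp$ they correspond to the common tangents of two disjoint convex curves. These \emph{light-like points} divide $\gamma$ into four open arcs, alternately space-like and time-like.

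\begin{defn}
Let $\alpha$ be a time-like arc with endpoints $E_1,E_2$. The tangents at $E_1$ and $E_2$ meet at the \emph{focus} $F$ of $\alpha$. The \emph{corner} of $\alpha$ is the closed region outside the table bounded by $\alpha$, $FE_1$ and $FE_2$. The oval is \emph{admissible} if neither of its time-like arcs has a centre of curvature in its own corner.
\end{defn}

Here a centre of curvature is a point of the projective plane at which a normal touches the envelope of the normals.

\begin{lemma}
There is an affine chart $(u,v)$ containing the corner, in which $F=(0,0)$, $E_1=(0,v_0)$, $E_2=(u_0,0)$ with $u_0,v_0>0$, and in which the dual quadratic form on the lines $\xi u+\eta v=p$ is
\begin{equation}
Q(\xi,\eta,p)=\xi\eta+\kappa p^2 .
\end{equation}
\end{lemma}

\begin{proof}
In $\Mink^2$ take null coordinates centred at $F$, with metric $4\,du\,dv$. On $\Hyp$, lift $F$ so that $\ip{F}{F}=1$ and the points of $\alpha$ are positive combinations of $F,E_1,E_2$. The lines $FE_i$ are light-like, so $\ep_i=\ip{F}{E_i}=\pm1$. The arc is time-like, so $c=\ip{E_1}{E_2}>1$, and the vectors $F-\ep_1E_1$ and $E_2-cE_1$ at $E_1$ have the same time orientation. Their product $\ep_2-\ep_1c$ is thus negative, which gives $\ep_1=1$. Similarly $\ep_2=1$. Use the chart $F+ue_1+ve_2$, where $e_1,e_2$ are positive multiples of the null vectors $E_2-F$, $E_1-F$ with $\ip{e_1}{e_2}=2$.
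\end{proof}

The tangents to $\alpha$ are the lines $e^{-\psi}u+e^{\psi}v=h(\psi)$, $\psi\in\R$, with points of contact
\[
u=\tfrac12e^{\psi}(h-h'),\qquad v=\tfrac12e^{-\psi}(h+h').
\]
We have $|h'|<h=O(e^{-|\psi|})$ and $\rho:=h-h''>0$, so $u$ increases and $v$ decreases with $\psi$. Put
\[
\widehat\Omega=\{(u,v): e^{-\psi}u+e^{\psi}v\ge h(\psi)\text{ for all }\psi\}.
\]
The corner is the closure of $\{u,v\ge0\}\setminus\widehat\Omega$. With $A_\pm=1+\kappa h(h\pm h')$, the tangent and normal lines are
\begin{equation}\label{tn}
\mathbf t=\frac{(e^{-\psi},\,e^{\psi},\,h)}{\sqrt{1+\kappa h^2}},\qquad
\mathbf n=\frac{(-e^{-\psi}A_+,\,e^{\psi}A_-,\,h')}{\sqrt{A_+A_--\kappa h'^2}} .
\end{equation}
They are $Q$-orthogonal, and $Q(\mathbf t)=1=-Q(\mathbf n)$. We write the normal as
\[
-e^{-\chi}u+e^{\chi}v=\nu,\qquad e^{2\chi}=e^{2\psi}A_-/A_+,\qquad \nu=h'/\sqrt{A_+A_-}.
\]
Note that a family of lines $-e^{-x}u+e^xv=f(x)$ touches its envelope at the point $\frac12\big(e^x(f'-f),e^{-x}(f'+f)\big)$. Hence
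\begin{equation}\label{envelope}
\text{the envelope point lies in }\{u,v\ge0\}\iff f'\ge|f| .
\end{equation}

\begin{lemma}\label{chi}
We have $d\chi/d\psi>0$, and $\chi-\psi$ is bounded. The corner of $\alpha$ contains no centre of curvature if and only if
\begin{equation}\label{adm}
\nu'(\chi)<|\nu(\chi)|\quad\text{for all }\chi\in\R .
\end{equation}
\end{lemma}

\begin{proof}
Differentiation gives
\[
2\frac{d\chi}{d\psi}=2+\kappa h\rho\Big(\frac1{A_+}+\frac1{A_-}\Big)-\frac{\kappa(h+h')^2}{A_+}-\frac{\kappa(h-h')^2}{A_-}.
\]
The last two fractions are less than $(h+h')/h$ and $(h-h')/h$, whose sum is $2$. Next, differentiating the equation of the normal along $\alpha$ gives $\nu'<e^{-\chi}u+e^{\chi}v$. So the centre of curvature lies on the outer side of $\alpha$, and it belongs to the corner exactly when it belongs to the quadrant. Now apply \eqref{envelope}.
\end{proof}

\section{Billiards within Ovals}\label{Billiards}

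Let $V$ be a vector at $\gamma(s)$ with $\ip{V}{V}=\pm1$. Put $P=\ip{V}{\gamma'}$ and $N=\ip{V}{J\gamma'}$, where $J$ acts by $1$ and $-1$ on the two null directions, ordered so that $N>0$ when $V$ points inwards. Then $(s,P,N)$ lies on the smooth surface
\[
\M_\pm=\{P^2-N^2=\pm g(s)\}.
\]
We take $\M_+$ and $\M_-$ as the phase spaces of space-like and time-like trajectories. Besides the unit vectors, each contains one additional line over every light-like point. The set $N=0$ consists of four \emph{grazing circles}: two in $\M_+$ over the space-like arcs and two in $\M_-$ over the time-like arcs.

Reflection is the involution $\sigma(s,P,N)=(s,P,-N)$. Let $\iota$ be the involution which transports $V$ along its line to the other end of the chord. The billiard map is $T=\sigma\iota$. It preserves $\{N>0\}$ and the form $\omega=ds\wedge dP$, which is the pull-back of the invariant area form on oriented lines \cite{KT}. The involution $R(s,P,N)=(s,-P,N)$ commutes with $\sigma$, and $RTR=\sigma T\sigma=T^{-1}$.

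A continuous extension of the reflection to light-like points appears in \cite{KT}. We need an analytic one.

\begin{prop}\label{regular}
The maps $\iota$ and $T$ extend to analytic diffeomorphisms of $\M_\pm$. In coordinates $(\varphi,N)$ near a grazing circle, with $\varphi\in\R/2\pi\Z$ suitably oriented,
\[
T(\varphi,N)=\big(\varphi+a(\varphi)N+O(N^2),\,N+O(N^2)\big),\qquad a>0 .
\]
\end{prop}

\begin{proof}
Only the additional lines need attention. Let $\gamma(s_0)$ be light-like. Choose a null frame with $\ip{f_1}{f_2}=1/2$ and $\gamma'=g_1f_1+g_2f_2$, where $g_2$ has a simple zero at $s_0$. For $V=\pm B^{-1}f_1+Bf_2$, the numbers $P+N$ and $P-N$ are $g_1B$ and $\pm g_2/B$ in some order. So $B$ and $C=(s-s_0)/B$ are coordinates on $\M_\pm$, and the additional line is $B=0$.

The chord has direction $BV=\pm f_1+B^2f_2$. Its second endpoint $s'$ is analytic in $(s,B^2)$ and equals $s_0$ at $(s_0,0)$. Since $s-s_0=BC$, the difference $s'-s_0$ is divisible by $B$. The transport of $BV$ to $\gamma(s')$ is analytic, and its $f_1$-component equals $\pm1$ on $B=0$. Hence $B'/B$ is analytic and equals $1$ there, and $C'=(s'-s_0)/B'$ is analytic.

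The map $T$ fixes the grazing circles pointwise, and $\omega$ vanishes simply on them. This gives the form of the second component. Finally, $a\neq0$ means that the reflections $d\iota$ and $d\sigma$ differ. At an ordinary point this holds because $s'-s$ is comparable to $N$. At a light-like point $d\iota$ preserves $dB$, while $d\sigma$ takes it to a multiple of $dC$.
\end{proof}

Thus $T$ is an area-preserving twist map in a thin collar of each grazing circle. We fix such collars.

\begin{defn}
The billiard is \emph{integrable near the boundary} if every grazing circle has a neighbourhood in $\{N\ge0\}$ which is continuously foliated by closed $T$-invariant curves, the circle being a leaf. It has the \emph{Poncelet property near the boundary} if, for every sufficiently small rational $l/k>0$, each collar contains an invariant graph with rotation number $l/k$ on which $T^k=\id$.
\end{defn}

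\begin{theorem}\label{main}
For an admissible oval $\gamma$ on $\Hyp$ or in $\Mink^2$, the following are equivalent:
\begin{enumerate}[(i)]
\item $\gamma$ is a conic, that is, a component of a transverse $\Hyp$-ellipse in the sense of \cite{GR}, or an ellipse in $\Mink^2$;
\item the billiard is integrable near the boundary;
\item the billiard has the Poncelet property near the boundary.
\end{enumerate}
\end{theorem}

Two of the implications are standard. If $\gamma$ is a conic, the quadratic form of the dual conic, evaluated on unit lines, equals $c(s)N^2$ with $c\neq0$. This is a first integral, and (ii) follows. Suppose (ii) holds. The leaves are graphs by Birkhoff's theorem, and their rotation number is continuous and monotone. It cannot equal $l/k$ on an interval of leaves, since Poincar\'e recurrence would give $T^k=\id$ on an annulus, against the twist. So the leaf with rotation number $l/k$ is a limit of leaves on which $T^k$ advances every point by more than $l$ turns, and of leaves on which it advances every point by less. This gives (iii).

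Sections \ref{Normal}--\ref{Continuation} prove that (iii) implies (i).

\section{The Poncelet Property and a Normal Form}\label{Normal}

\begin{prop}\label{nf}
Suppose the Poncelet property holds. Then near each grazing circle there are real-analytic coordinates $(\varphi,t)$, with $t/N>0$, in which
\[
T=(\varphi+t,\,t),\qquad \sigma=(\varphi,-t),\qquad R=(-\varphi,t),\qquad \omega=c(t)\,d\varphi\wedge dt .
\]
Every germ of a holomorphic $T$-invariant function at a point of the circle is a function of $t$.
\end{prop}

\begin{proof}
Start with coordinates $(\varphi,r)$, $r=N$, in which $R=(-\varphi,r)$. All changes of coordinates will commute with $R$. Write
\[
S(\varphi,r)=(\varphi+r,r),\qquad T=S+e,\qquad \mathcal LX=X\circ S-DS\cdot X .
\]
Up to quadratic terms, conjugation by $\id+X$ replaces $e$ by $e-\mathcal LX$. To the same accuracy, the identity $TRT=R$ says that
\begin{equation}\label{rev}
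e=e^\sharp,\qquad\text{where }\ e^\sharp(\varphi,r)=(e^1-e^2,\,-e^2)(-\varphi-r,\,r)
\end{equation}
and superscripts denote components. One checks that $(\mathcal LX)^\sharp=\mathcal L(RXR)$.

\emph{Finite order.} Initially $T=(\varphi+ar+\dots,\,r+br^2+\dots)$ with $a(\varphi)>0$ even and $b(\varphi)$ odd. Multiplying $r$ by $\exp(-\int b/a)$ and by a constant, and reparametrizing $\varphi$, we achieve $a=1$, $b=0$. Suppose $e=(r^df_1(\varphi),r^{d+1}f_2(\varphi))+\dots$ with $d\ge2$. By \eqref{rev}, $f_1$ is even and $f_2$ is odd. These terms are removed by $X=(r^{d-1}X_1,r^dX_2)$, where $X_2'=f_2$ and $X_1'=X_2+f_1$. Hence we may assume that $e=O(r^d)$ with $d$ as large as we wish.

\emph{Resonances.} Let $D(\varrho)=\{|\Im\varphi|<\varrho,\ |r|<\varrho\}$ and $E(\varrho)=D(\varrho)\cap S^{-1}D(\varrho)$. Suppose $|e|\le\ep$ on $E(\varrho)$. Take $\delta<\varrho/10$ and $n=\lceil3\delta^{-1}\log(1/\ep)\rceil$. We write $x\lesssim y$ if $|x|\le Cn^Cy$ with an absolute constant $C$, and assume that $\ep$ is smaller than a large fixed negative power of $n$. The Fourier coefficients of $e$ satisfy
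\[
|e_k(r)|\le\ep\,\mathrm e^{-|k|\varrho}m_k(r),\qquad m_k(r)=\max(1,|\mathrm e^{ikr}|),
\]
while $|\mathrm e^{ik\varphi}|m_k(r)\le \mathrm e^{|k|\varrho'}$ on $E(\varrho')$. So the modes $|k|>n$ contribute $\lesssim\ep^2$ on $E(\varrho-\delta)$. By \eqref{rev}, the mean of the second component satisfies $e^2_0\lesssim\ep^2$ for $|r|<\varrho-\delta$.

Let $0<|k|\le n$ and $\mu\in(2\pi/k)\Z$, $|\mu|<\varrho-\delta$. There is an invariant graph with rotation angle $\mu$ on which $T^k=\id$; for $\mu<0$ use $\sigma$, and for $\mu=0$ take the grazing circle. On this graph $\det DT^k=1$. In $n$ steps, real orbits starting on $r=\mu\pm\delta/2$ get many turns ahead of, respectively behind, the orbits on the graph. By the twist property the graph lies between these two circles, and periodicity then gives $r-\mu\lesssim\ep$ on it.

By Rouch\'e's theorem, the condition that $T^{|k|}$ advance $\varphi$ by $|k|\mu$ has a unique solution $r(\varphi)$ with $|r-\mu|<\delta/4n$, holomorphic for $|\Im\varphi|<\varrho-\delta$. For real $\varphi$ it is our graph. Hence $T^k=\id$ and $\det DT^k=1$ on the whole complex curve. Expanding these identities in $e$, we see that the sums of $e^2$, and of $\partial_\varphi e^1+\partial_re^2-\partial_\varphi e^2$, over the points $(\varphi+j\mu,\mu)$, $0\le j<|k|$, are $\lesssim\ep^2$. Their $k$-th Fourier coefficients give
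\begin{equation}\label{res}
|e^2_k(\mu)|+|ik\,e^1_k(\mu)+(e^2_k)'(\mu)|\lesssim\ep^2\mathrm e^{-|k|(\varrho-\delta)} .
\end{equation}

\emph{Division.} Choose a circle centred at $0$, of radius between $\varrho-2\delta$ and $\varrho-\delta$, on which $m_k(z)\lesssim|\mathrm e^{ikz}-1|$. Put
\[
\Pi_kf(r)=\frac1{2\pi i}\oint\frac{f(z)\,dz}{(\mathrm e^{ikz}-1)(z-r)} .
\]
The residue theorem gives
\begin{equation}\label{div}
f(r)-(\mathrm e^{ikr}-1)\Pi_kf(r)=\sum_\mu f(\mu)\,\frac{\mathrm e^{ikr}-1}{ik(r-\mu)},
\end{equation}
and each fraction on the right is bounded by $m_k(r)$. Set $X^2_k=\Pi_ke^2_k$. Differentiating \eqref{div} at $\mu$ and using \eqref{res}, we find that $(e^1_k+X^2_k)(\mu)$ also obeys the bound \eqref{res}. Set $X^1_k=\Pi_k(e^1_k+X^2_k)$, now using a circle of radius between $\varrho-4\delta$ and $\varrho-3\delta$, and set $X_0=(0,-e^1_0)$. Then $X=\sum_{|k|\le n}X_k\mathrm e^{ik\varphi}$ satisfies
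\[
X\lesssim\ep\ \text{ on }D(\varrho-5\delta),\qquad \mathcal LX-e\lesssim\ep^2\ \text{ on }E(\varrho-5\delta).
\]
By \eqref{rev} the same holds for $(X+RXR)/2$. Conjugating with this field, we obtain a new error $\lesssim\ep^2$ on $E(\varrho-8\delta)$.

We iterate with $\delta_j=2^{-j}\varrho_0/100$. The scheme converges once $\ep_0$ is smaller than a fixed power of a small $\varrho_0$, and the finite order step provides this. We obtain coordinates with $T=(\varphi+t,t)$ and $R=(-\varphi,t)$.

If $f(\varphi+t,t)=f(\varphi,t)$, induction on the powers of $t$ gives $\partial_\varphi f=0$. Applied to the density of $\omega$, to $t\circ\sigma$ and to $\partial_\varphi(\varphi\circ\sigma)$, this gives the form of $\omega$ and shows that $\sigma=(\varphi+c_1(t),-t)$. Since $\sigma$ commutes with $R$, we have $c_1=0$.
\end{proof}

\section{Complex Lines and an Obstacle Problem}\label{Obstacle}

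In this section $\alpha$ is a time-like arc satisfying \eqref{adm}. No integrability is assumed.

\subsection{The Obstacle}
We describe complex unit lines by
\[
\big(e^{-\zeta}\sqrt{1-\kappa w^2},\ e^{\zeta}\sqrt{1-\kappa w^2},\ w\big),\qquad \zeta=x+iy,\quad \kappa|\Re w|<1,
\]
with the principal square root. This is the line
\begin{equation}\label{line}
e^{-\zeta}u+e^{\zeta}v=p,\qquad p=w/\sqrt{1-\kappa w^2}.
\end{equation}
The invariant area form on the quadric $Q=1$ is $d\zeta\wedge dw$, so on $\M_-$ the form $\omega$ is a fixed real multiple of it. Let $\Sigma$ be the strip $0<y<\pi$ and $\Sigma^-$ its lower half $0<y<\pi/2$. We call $y=\pi/2$ the \emph{midline}. For $\zeta$ on the midline and $w$ imaginary, \eqref{line} is a real space-like line, and on $\M_+$ the form $\omega$ is a fixed multiple of $dx\wedge d\Im w$.

\begin{lemma}\label{W}
The lines $\mathbf t(\psi)\cos\delta+i\,\mathbf n(\psi)\sin\delta$, $0\le\delta\le\pi$, form a graph $w=w_0(\zeta)$ over $\overline\Sigma$, with $w_0=O(e^{-|x|})$. Moreover $w_0=W_y+iW_x$ for a real-analytic function $W$ which is symmetric about the midline, vanishes on $\partial\Sigma$, and satisfies $W_y>0$ in $\Sigma^-$ and $\Delta W<0$ in $\Sigma$.
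\end{lemma}

\begin{proof}
For fixed $\psi$, the ratio $e^{2\zeta}=\eta/\xi$ is a real M\"obius function of $i\tan\delta$. It runs over the circle with diameter $[-e^{2\chi},e^{2\psi}]$. By Lemma \ref{chi} both ends of the diameter move outwards with non-zero speed. So $(\psi,\delta)\mapsto\zeta$ is an orientation-preserving diffeomorphism onto $\overline\Sigma$, which takes $\delta=\pi/2$ to the midline. The decay, the symmetry and the sign of $\Re w_0$ follow from \eqref{tn}.

These lines are the points of the complexified $\M_-$ at which $s$ and $P=\pm|g|^{1/2}\cos\delta$ are real. Hence $d\zeta\wedge dw_0$ is real, and non-zero in $\Sigma$. The first fact means that $\Im(w_0\,d\zeta)=dW$ for some $W$, and the second that $\Delta W\neq0$. We normalize $W$ to vanish on $\partial\Sigma$, where $w_0$ is real. Then $W$ has an interior maximum, so $\Delta W<0$.
\end{proof}

Let $0<\lambda<\lambda_\alpha:=\max W$. Denote by $U=U_\lambda$ the solution of the obstacle problem:
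\begin{equation}\label{obst}
\begin{gathered}
U\ge W\ \text{ and }\ \Delta U\le0\ \text{ in }\Sigma,\qquad \Delta U=0\ \text{ in }G:=\{U>W\},\\
U\to\lambda\ \text{ at }\partial\Sigma\text{ and at infinity}.
\end{gathered}
\end{equation}
After a conformal map onto the disc this is the classical problem, which has a unique solution, of class $C^{1,1}$ \cite[Chapter 1]{Fri}. The solution is symmetric about the midline, and $\lambda\le U\le W+\lambda$. The contact set $K=\{U=W\}$ is compact. It has more than one point, since otherwise $U$ would be harmonic and equal to $\lambda$. The set $G$ is connected, because $U-W$ is subharmonic there and cannot vanish on the whole boundary of a component.

Put $w=U_y+iU_x$. This function is holomorphic in $G$, equals $w_0$ on $K$, is real on $\partial\Sigma$ and is imaginary on the midline. In the variable $a=e^\zeta$, the function $U$ extends by reflection across $\R\cup\{\infty\}$. By symmetry,
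\begin{equation}\label{q}
w=a\,q(a^2),
\end{equation}
where $q$ is holomorphic on the sphere outside the image of $K$, is real on the real axis and vanishes at infinity. The maximum principle gives $\kappa|\Re w|<1$ and
\begin{equation}\label{wbound}
|w|\le\max_K|w_0| .
\end{equation}
Thus \eqref{line} defines a line $p=p(\zeta)$ for every $\zeta\in\overline\Sigma$. From $U\le W+\lambda$ we get $p(x)\le h(x)$ on $y=0$.

\subsection{Real Points}
For a real point $z=(u,v)$ put $p_z(\zeta)=e^{-\zeta}u+e^\zeta v$. If $\zeta\in\Sigma^-$, then $z\mapsto p_z(\zeta)$ is an orientation-preserving isomorphism $\Lambda_\zeta:\R^2\to\C$. So the line over $\zeta$ has a unique real point $\mathbf r(\zeta)$, and for every $z$
\begin{equation}\label{r}
\mathbf r(\zeta)-z=\Lambda_\zeta^{-1}\big(p(\zeta)-p_z(\zeta)\big).
\end{equation}
If $\zeta\in K$ then $\mathbf r(\zeta)\in\alpha$. Over the points of $K$ on the midline we have the normals of $\alpha$. Since $\|\Lambda_\zeta^{-1}\|=O(1/|y-\pi/2|)$, we obtain for $\zeta$ tending vertically to a point $\zeta_0$ of the midline:
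\begin{equation}\label{limit}
p-p_z=o(\zeta-\zeta_0)\quad\Longrightarrow\quad \mathbf r(\zeta)\to z .
\end{equation}

\begin{lemma}\label{corner}
All points $\mathbf r(\zeta)$ lie in the corner. The envelope of the real lines over the midline points of $G$ lies in $\{u,v\ge0\}\setminus\widehat\Omega$.
\end{lemma}

\begin{proof}
The coordinates of $\mathbf r$ are
\[
u=\Im(pe^{-\zeta})/\Im e^{-2\zeta},\qquad v=\Im(pe^{\zeta})/\Im e^{2\zeta}.
\]
The numerators are bounded and harmonic in $G\cap\Sigma^-$, and vanish for $y=0$ and $y=\pi/2$. Since $u,v>0$ on $K\cap\Sigma^-$, the maximum principle gives $u,v\ge0$ in $\Sigma^-$.

Let $z$ be interior to $\widehat\Omega$ and put $D=p-p_z$. This function is negative on $y=0$, imaginary on the midline, and asymptotic to $-p_z$ as $x\to\pm\infty$. So it omits the ray $(0,\infty)$ on the boundary of a long rectangle in $\overline{\Sigma^-}$, and its degree about any $\ep>0$ is zero.

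On $K\cap\overline{\Sigma^-}$ we have $D=p_{z'-z}$, where $z'\in\alpha$ depends on $\zeta$. It can vanish only on the midline, when $z$ lies on the normal at $z'$. Then both coordinates of $z'-z$ are negative, so $\Re D\le0$ at the nearby points of $K\cap\overline{\Sigma^-}$. Therefore, for small $\ep>0$, all solutions of $D=\ep$ lie in $G\cap\Sigma^-$. They have positive index, so there are none. By the open mapping theorem $D$ has no zero in $G\cap\Sigma^-$, that is, $\mathbf r\neq z$.

By \eqref{limit}, an envelope point $z$ lies in the quadrant, and $p-p_z$ has a multiple zero $\zeta_0$ on the midline. Suppose $z\in\widehat\Omega$. For $d$ in the open positive quadrant, $p_d(\zeta_0)/i$ takes both signs. Hence for a suitable small $d$, the function $p-p_{z+d}$ has a pair of zeros off the midline, one of them in $\Sigma^-$. As $z+d$ is interior to $\widehat\Omega$, this is impossible.
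\end{proof}

\subsection{The Free Boundary}

\begin{theorem}[{\cite[Theorem 1.1]{Sak}}]\label{sakai}
Let $G\subset\C$ be open and let $\zeta_0$ be a non-isolated point of $\partial G$. Suppose that, near $\zeta_0$, some function of class $C^1(\overline G)$ vanishes with its gradient on $\partial G$, and that its Laplacian in $G$ extends to a positive real-analytic function in a neighbourhood of $\zeta_0$. Then one of the following holds in a small disc about $\zeta_0$:
\begin{enumerate}[(a)]
\item $\partial G$ is a regular analytic arc, and $G$ lies on one side of it;
\item the complement of $G$ is contained in a regular analytic arc;
\item $G$ has two components, bounded by regular analytic arcs which are tangent at $\zeta_0$;
\item $\partial G$ is a cusp $\zeta(\tau)$, $\tau\in\R$, where $\zeta(\tau)-\zeta_0$ is holomorphic with a double zero at $0$, and $\zeta$ maps an upper half-disc univalently into $G$.
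\end{enumerate}
\end{theorem}

\begin{prop}\label{jordan}
The set $K$ is a closed disc bounded by a regular analytic curve. It meets the midline in a segment $x_1\le x\le x_2$ with $x_1<x_2$.
\end{prop}

\begin{proof}
We apply Theorem \ref{sakai} to $U-W$. At an isolated point of $K$, and in case (b), the continuous function $p$ is holomorphic near $\zeta_0$. In the other cases each local component of $G$ is parametrized by a half-disc, on whose diameter $p$ is real-analytic. So $p$ extends holomorphically in the parameter $\tau$.

First let $\zeta_0\in\partial K\cap\Sigma^-$, $z=\mathbf r(\zeta_0)$ and $D=p-p_z$. The function $D$ does not vanish identically on $G$, since $p$ decays at infinity. By \eqref{r} and Lemma \ref{corner}, there is an open half-plane of directions along which $D$ cannot tend to $0$. This excludes isolated points and case (b). It also forces $D$ to have a simple zero in $\tau$, which excludes (d), because $D$ is Lipschitz in $\zeta$. In case (c) the two components would give the same non-zero value of $dD/d\zeta$, computed along the common tangent, and $D$ would cover two opposite half-planes of directions. So (a) holds and $dD/d\zeta\ne0$.

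It follows that $\mathbf r|_G$ extends to an orientation-preserving local diffeomorphism which takes $\partial K$ into $\alpha$ and $G$ into the corner. Hence $\psi$ is a coordinate on $\partial K$ near $\zeta_0$, and $G$ lies on the side of smaller $\delta$. In particular, a curve $\psi=\mathrm{const}$ cannot leave $K$ as $\delta$ increases to $\pi/2$. So every point of $K$ is joined within $K$ to the set $I$ of its midline points. If $I$ were a single point, $K$ would lie on one curve $\psi=\mathrm{const}$, and by the above it would reduce to $I$. Thus $I$ has more than one point.

On the midline write $p=if$. Then
\begin{equation}\label{fnu}
f=U_x/\sqrt{1+\kappa U_x^2},\qquad \nu=W_x/\sqrt{1+\kappa W_x^2}.
\end{equation}
Suppose $I$ has a gap. At a maximum of $U-W$ in the gap we have $f=\nu$ and $f'\le\nu'$. By \eqref{adm}, $f'<|f|$ there, which contradicts Lemma \ref{corner} and \eqref{envelope}. So $I$ is a segment and $K$ is connected.

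Finally, suppose that (b), (c) or (d) holds at $\zeta_0\in I$. Since $I\subset K$, the arcs in question are tangent to the midline. The quotient $(p(\zeta)-p(\zeta_0))/(\zeta-\zeta_0)$ is holomorphic in $\tau$ (in $\zeta$ in case (b)) and tends to $i\nu'$ along $\partial K$. So it has the same limit in the vertical direction. By \eqref{limit}, $\mathbf r$ then tends to a centre of curvature of $\alpha$, which contradicts Lemma \ref{corner}. Hence (a) holds everywhere. Since $K$ and $G$ are connected, $K$ is a disc.
\end{proof}

\begin{prop}\label{analytic}
The curve $\partial K$ depends real-analytically on $\lambda\in(0,\lambda_\alpha)$. The function $q$ extends holomorphically across the image of this curve, jointly analytically in $\lambda$. The derivative $\partial_\lambda q$ has no finite zero on or outside that image.
\end{prop}

\begin{proof}
We work in the plane $m=e^{2\zeta}$, where $K$ is symmetric about the real axis. Write $w_0e^{-\zeta}=\Phi(m,\bar m)$. The derivative $\Phi_2$ in the second argument does not vanish on $K$, because $\Delta W\neq0$. Let $f(\tau)=f_1\tau+f_0+f_{-1}\tau^{-1}+\cdots$ map $|\tau|>1$ conformally onto the exterior of $K$, with real coefficients, and let $j=q\circ f$. Then
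\begin{equation}\label{RH}
j(\tau)-\Phi\big(f(\tau),f(1/\tau)\big)=0 .
\end{equation}
Let $\mathcal A$ be the Banach algebra of real Laurent series with $\sum|c_n|\varrho^{|n|}<\infty$, for $\varrho>1$ close to $1$. Let $\mathcal A_-$ consist of the series without positive powers, and $\mathcal A_s$ of those invariant under $\tau\mapsto1/\tau$. Then $\mathcal A=\mathcal A_-+\mathcal A_s$, and the two summands share only the constants. The left side of \eqref{RH} is an analytic map from a neighbourhood of $(f,j)$ in $\tau\mathcal A_-\times\tau^{-1}\mathcal A_-$ to $\mathcal A$.

Write variations as $\dot f=\tau f'X$ and $\dot j=\tau j'X+\tau^{-1}Y$, with $X,Y\in\mathcal A_-$. Then $\dot q\circ f=\tau^{-1}Y$. Using the $\tau$-derivative of \eqref{RH}, we find that $\tau$ times the linearization is
\[
Y-\Phi_2\,f'(1/\tau)\,\big(X(\tau)+X(1/\tau)\big).
\]
The coefficient $\Phi_2f'(1/\tau)$ has winding number zero, so it equals $\pm e^{\phi_-}e^{\phi_s}$ with $\phi_-\in\mathcal A_-$, $\phi_s\in\mathcal A_s$. Dividing by $e^{\phi_-}$, we see that the linearization is onto, and that its kernel is a line, on which $Y$ is proportional to $e^{\phi_-}$. By the implicit function theorem, the nearby solutions of \eqref{RH} form an analytic curve, along which $\dot q$ has no finite zero.

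Each nearby solution defines $w$ by \eqref{q}, and a harmonic function $U=\Im\int w\,d\zeta$ with the same Cauchy data as $W$ on the new curve. This function is constant on $\partial\Sigma$. It exceeds $W$ just outside the curve because $\Delta W<0$, and elsewhere by continuity. Extended by $W$ inside the curve, it solves \eqref{obst} for its own boundary value $\lambda$. The derivative $\dot U$ is harmonic, non-constant and zero on $\partial K$, so $\dot\lambda\neq0$. The result follows from the uniqueness in \eqref{obst}.
\end{proof}

\section{Continuation of the Invariant Curves}\label{Continuation}

From now on $\gamma$ is admissible and has the Poncelet property. We first identify the solutions of \eqref{obst} for small $\lambda$ with invariant curves of imaginary rotation angle.

Let $(\varphi,t)$ be the coordinates of Proposition \ref{nf} at the grazing circle of $\alpha$, extended to the complex domain, with $\varphi=0,\pi$ at $E_1,E_2$. Since $\iota=(\varphi+t,-t)$, the unit line of a phase point is a function $\ell(\vartheta,t^2)$ of $\vartheta=\varphi+t/2$ and $t^2$. It is odd in $\vartheta$, because $R\sigma$ reverses the orientation of the line. We choose its sign so that $\ell=\mathbf t$ for $t=0$, $0<\vartheta<\pi$.

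\begin{lemma}\label{start}
For small $\tau>0$, the lines $\ell(\vartheta,-\tau^2)$ with $0<\Im\vartheta<\tau/2$ are the lines over $G$ for the solution of \eqref{obst} with some $\lambda=\lambda(\tau)$. Here $\lambda'(\tau)>0$, and $\lambda\to0$ as $\tau\to0$.
\end{lemma}

\begin{proof}
Near $E_1$, the function $\ell$ has a simple pole on the curve $B=0$ of Proposition \ref{regular}. This curve is transverse to $t=0$ and invariant under $\iota$ and $R\sigma$, so it is $\vartheta=0$. The residue is a multiple of the light-like tangent $(1,0,0)$. Hence the last two components of $\ell$ are holomorphic and vanish there, and the second has a simple zero because $Q=1$. The same holds at $\vartheta=\pi$ with the first two components exchanged. So $w$ is holomorphic and $a=e^\zeta$ is meromorphic in $\vartheta$, and both are odd. For $t=0$, $a$ is a diffeomorphism of $\R/2\pi\Z$ onto $\R\cup\{\infty\}$. It is therefore univalent in a fixed strip for small $t$.

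Thus $a$ maps $0<\Im\vartheta<\tau/2$ onto the region $G_\tau$ between $\R\cup\{\infty\}$ and a closed curve $J_\tau$ in the upper half-plane. The form $w\,d\zeta$ is holomorphic on $\overline{G_\tau}$ and real on the real axis. Points of $J_\tau$ correspond to real $\varphi$ and $t=i\tau$. Since $s$ and $P$ are even in $t$ and $N$ is odd, $s$ and $P$ are real there and $N$ is imaginary. So these are lines of Lemma \ref{W}, and $w=w_0$ on $J_\tau$. The curves $J_\tau$ are regular level curves of $t^2$ in the $(s,P)$-plane, so they move inwards with non-zero speed.

Consequently $U=\Im\int w\,d\zeta$ has the Cauchy data of $W$ on $J_\tau$ and a constant value $\lambda(\tau)$ on the real axis, which tends to $0$ with $\tau$. The harmonic function $\partial_\tau U$ vanishes on $J_\tau$. Differentiating $\nabla(U-W)=0$ along the moving curve shows that its normal derivative into $G_\tau$ is $|\Delta W|$ times the speed. Hence $\lambda'>0$ and $\partial_\tau U>0$ in $G_\tau$, and integration in $\tau$ gives $U>W$. Extended by $W$, the function $U$ solves \eqref{obst}.
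\end{proof}

Now let $\lambda\in(0,\lambda_\alpha)$ be arbitrary. Consider the lines with $a=ib$, where $b$ is real and $|b|\le b_1=e^{x_1}$. They are the real lines
\begin{equation}\label{fund}
u=b^2\big(v-c(b^2,\lambda)\big),\qquad c=p/a .
\end{equation}
For $b=\pm b_1$ we get a normal of $\alpha$, whose foot we call a \emph{turning point}. For $b=0$ we get the tangent at $E_1$. The inequality $p\le h$ gives $c(0,\lambda)=q(0)\le v_0$ for all $\lambda$, and it is strict because $\partial_\lambda q(0)\ne0$. Near $E_1$ the oval is $u=k(v-v_0)^2+\cdots$ with $k>0$. So for small $b$ the line \eqref{fund} meets it at $\gamma(s(\pm b))$, where $s(b)$ is analytic, $s'(0)\neq0$, and $\gamma(s(b))\in\alpha$ for $b>0$.

For $0<|b|<b_1$ the line has positive slope, and by Lemma \ref{corner} its envelope point lies in the corner and off $\gamma$. So the line crosses $\alpha$, and neither endpoint of the chord is stationary. Hence $s(b)$ is analytic on $[-b_1,b_1]$ and $s'\neq0$ in the interior. The inward unit vectors along these chords at $\gamma(s(b))$ form a curve in $\M_+\cap\{N>0\}$. It is analytic also at $b=0$, since $B$ and $s-s_0$ have simple zeros there.

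On the imaginary $a$-axis, $dU=q\,db$. By Proposition \ref{analytic}, the function $\theta=-\frac12\partial_\lambda U$ is therefore a regular parameter. It takes the values $-1,-\frac12,0$ at $b=-b_1,0,b_1$. Denote our curve by $\Gamma(\theta,\lambda)$. It is analytic near $[-1,0]\times(0,\lambda_\alpha)$. Since $dx\wedge dU_x=d(\partial_\lambda U)\wedge d\lambda$, we have
\begin{equation}\label{area}
\Gamma^*\omega=\pm c_0\,d\theta\wedge d\lambda,
\end{equation}
where $c_0\neq0$ is a universal constant. Let $\beta$ be the space-like arc which begins at $E_1$.

\begin{lemma}\label{extend}
The map $\Gamma$ extends to an analytic local diffeomorphism from $\R\times(0,\lambda_\alpha)$ to $\M_+$, with
\[
\Gamma(\theta+1,\lambda)=T\Gamma(\theta,\lambda),\qquad\Gamma(-\theta,\lambda)=R\Gamma(\theta,\lambda).
\]
For small $\lambda$, in the normal coordinates of $\beta$, we have $\Gamma=(t\theta,t)$ with $t=t(\lambda)\to0$.
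\end{lemma}

\begin{proof}
Multiplying $(P,N)$ by $\pm i$ identifies the complexifications of $\M_-$ and $\M_+$, and commutes with $\sigma$, $\iota$ and $R$. By Lemma \ref{start}, for small $\lambda$ and a suitable sign, the curve $\Gamma$ is the segment $t=i\tau$, $\varphi\in i[-\tau,0]$ in the normal coordinates of $\alpha$. Comparison of \eqref{area} with Proposition \ref{nf} shows that $\varphi$ is affine in $\theta$, so $\varphi=i\tau\theta$. Hence, for small $\lambda$, the first identity holds near $\theta=-1$ and the second near $\theta=0$. By analyticity they hold for all $\lambda$, and the first defines the extension.

The segment is close to the point $P=N=0$ over $E_1$, which lies on the grazing circles of both $\alpha$ and $\beta$. There the coordinate $t$ of $\beta$ is a $T$-invariant germ, and so it is a function of the coordinate $t$ of $\alpha$. It is thus constant along $\Gamma$, and \eqref{area} again makes the angle linear in $\theta$.
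\end{proof}

Let $\widetilde\alpha$ be the other time-like arc, $\widetilde F$ its focus, and $\widetilde E$ its common endpoint with $\beta$. The same construction at $\widetilde E$ gives a map $\widetilde\Gamma$. Put $\lambda_*=\min(\lambda_\alpha,\lambda_{\widetilde\alpha})$. We now write $s(\theta)$ for the first coordinate of $\Gamma(\theta,\lambda)$, lifted to $\R$, and orient $\gamma$ so that $\beta$ runs from $E_1$ to $\widetilde E$.

\begin{prop}\label{closed}
There is an analytic function $L>1$ on $(0,\lambda_*)$ such that
\begin{equation}\label{match}
\Gamma(\theta+L(\lambda),\lambda)=\widetilde\Gamma(\theta,\lambda),
\end{equation}
and $s'(\theta)>0$ for $0<\theta<L(\lambda)$.
\end{prop}

\begin{proof}
For small parameters, $\Gamma=(t\theta,t)$ and $\widetilde\Gamma=(\pi+t\theta,t)$ sweep out the same invariant circles. By \eqref{area}, their parameters have the same derivative in $t$ up to sign. Both are positive and tend to zero with $t$, so they coincide. This proves the statement for small $\lambda$, with $L=\pi/t$. Let $(0,\lambda_1)\subset(0,\lambda_*)$ be the maximal interval to which $L$ continues analytically. Then \eqref{match} holds on it. Since $\gamma(s(\frac12))=E_1$ and $\gamma(s(L-\frac12))=\widetilde E$, we never have $L=1$, so $L>1$.

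\emph{Monotonicity.} By construction $s'\neq0$ on $(0,1)$ and on $(L-1,L)$. Consider the first $\lambda$ for which $s'(\theta_0)=0$ at some $\theta_0\in[1,L-1]$. Then $s'\ge0$ on $[0,L]$, and $\gamma(s(\theta_0))$ is an interior point of $\beta$. To first order, the incoming and outgoing lines rotate about this point with non-zero speeds. They are reflections of each other, so they rotate in opposite senses. Hence $s'(\theta_0-1)\,s'(\theta_0+1)<0$, a contradiction.

\emph{A bound for $L$.} Over the closed arc $\overline\beta$, the curve $\Gamma$ is therefore a graph $P=P(s,\lambda)$, and $\partial_\lambda P\neq0$ by \eqref{area}. Since $P^2>g$, and $P^2\to g$ as $\lambda\to0$, the function $N^2=P^2-g$ increases with $\lambda$. So $N$ is bounded away from zero on these graphs as $\lambda\to\lambda_1$. On the other hand, a short chord with ends $s_1,s_2$ in $\overline\beta$ has squared length comparable to
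\[
(s_2-s_1)^2\big(g(s_1)+g(s_2)+O(|s_2-s_1|^2)\big)\ge \mathrm{const}\cdot|s_2-s_1|^3,
\]
so that $N=O(|s_2-s_1|^{1/2})$. Thus the steps along $\beta$ are bounded below, and $L$ is bounded as $\lambda\to\lambda_1$.

\emph{Continuation.} Suppose $\lambda_1<\lambda_*$, and let $L_1$ be a limit value of $L$ at $\lambda_1$. Then $\Gamma(L_1,\lambda_1)=\widetilde\Gamma(0,\lambda_1)$. Apply the local inverse of $\Gamma$ at $(L_1,\lambda_1)$ to $\widetilde\Gamma(0,\lambda)$. The result is analytic near $\lambda_1$, and equals $(L(\lambda),\lambda)$ on some interval to the left of $\lambda_1$. So $L$ continues past $\lambda_1$, a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
It remains to deduce (i) from (iii). We may assume $\lambda_*=\lambda_\alpha$, and we let $\lambda\to\lambda_*$. By \eqref{adm} and \eqref{fnu}, every critical point of $W$ on the midline is a strict maximum. So $W$ has a single maximum point, and $K\subset\{W\ge\lambda\}$ shrinks to it. Hence the two turning points of $\alpha$, which correspond to $x_1$ and $x_2$, tend to one point $z_*\in\alpha$. By \eqref{wbound}, $w\to0$ uniformly. So every limit of the lines \eqref{fund} passes through $F$.

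The chord from $\gamma(s(0))$ to $\gamma(s(1))$ is the normal at a turning point. Therefore $\gamma(s(1))$ tends to the other end $z^*\neq z_*$ of the normal at $z_*$. We have $s(0)<s(1)<s(L)$, and $\gamma(s(L))$ is the turning point of $\widetilde\alpha$ nearer to $\beta$. So $z^*$ lies on the closed arc which runs from $z_*$ through $\beta$ to the limit of that turning point. The same argument applies to the other space-like arc and the other turning point of $\widetilde\alpha$. If $\lambda_*<\lambda_{\widetilde\alpha}$, then by Proposition \ref{jordan} these two closed arcs share only $z_*$. Hence $\lambda_{\widetilde\alpha}=\lambda_*$, and both turning points of $\widetilde\alpha$ tend to $z^*$. Exchanging $\alpha$ and $\widetilde\alpha$, we get $\gamma(s(L-1))\to z_*$.

Fix $z\in\beta$. For $\lambda$ near $\lambda_*$ we then have $z=\gamma(s(\theta))$ with $L-1<\theta<1$. The incoming line at $z$ is that of $\Gamma(\theta-1,\lambda)$ and the outgoing line is that of $\widetilde\Gamma(\theta-L,\lambda)$. Both arguments lie in $(-1,0)$. Passing to the limit, we find that the reflection at $z$ takes the line $zF$ to the line $z\widetilde F$.

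Consider the quadratic form $Q_1(\ell)=\ell(F)\,\ell(\widetilde F)$ on lines. On the pencil through any $z\in\beta$, both $Q$ and $Q_1$ are invariant under the reflection. So the restriction of $Q_1/Q$ to this pencil has a critical point at the tangent line. The pencil is the tangent to the dual curve, and hence $Q_1/Q$ is constant along the dual of $\beta$. The two forms are not proportional: for $\kappa=1$ their ranks differ, and for $\kappa=0$ only $Q$ vanishes on the line at infinity. So the dual of $\beta$ lies on a conic. By analyticity, $\gamma$ is a conic.
\end{proof}

\section{Geometric Consequences and Examples}\label{Examples}

\begin{prop}\label{logc}
If $(\log h)''<0$ on both time-like arcs, the oval is admissible. This condition is open among ovals in the $C^2$ topology.
\end{prop}

\begin{proof}
Put $r=h'/h$. Where $r\ge0$, we have
\[
\nu e^{-\chi}=\frac{r\cdot he^{-\psi}}{1+\kappa h^2(1-r)} .
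\]
Here $r'<0$, the factor $he^{-\psi}$ decreases, and the denominator does not decrease. So $\nu'<\nu$. The case $r\le0$ is symmetric, and \eqref{adm} follows.

The condition is equivalent to $h\rho>4uv$, which is $C^2$-open on compact parts of $\alpha$. Near $E_1$ write the arc as $u=f(v_0-v)$. Then $e^{2\psi}=f'$, $\rho=4e^\psi f'/f''$ and $h>e^\psi v$, so it suffices that $f'^2>ff''$. Since $f(0)=f'(0)=0$, this holds as long as $f''$ stays within ten per cent of $f''(0)$, and hence uniformly for $C^2$-close ovals. The same applies near $E_2$.
\end{proof}

The inequality $h\rho>4uv$ bounds the curvature of the time-like arcs from above only, and nothing is required of the space-like arcs. In $\Mink^2$ the roles of the two pairs of arcs may be exchanged.

\begin{example}[Conics]
The dual of a conic oval passes through the light-like tangents $(1,0,0)$ and $(0,1,0)$. After a shift of $\psi$, its equation gives $1=2bh\cosh\psi+ch^2$ with $b>0$ and $b^2+c>0$. Therefore
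\[
\frac{h'}{h}=-\frac{b\sinh\psi}{\sqrt{b^2\sinh^2\psi+b^2+c}},
\]
which has negative derivative. So every conic oval satisfies the hypothesis of Proposition \ref{logc}.
\end{example}

\begin{cor}
Every transverse $\Hyp$-ellipse, and every ellipse in $\Mink^2$, has a $C^2$-neighbourhood in which the only ovals that are integrable near the boundary are conics. For every other oval in this neighbourhood, the Poncelet porism fails for some sequence of rotation numbers tending to zero.
\end{cor}

The neighbourhood does not depend on the width of the foliated region, nor on any bound for the higher derivatives of the oval.

\begin{remark}
Admissibility was used only to prevent the contact set $K$ from pinching or splitting. If that happens, $U_\lambda$ need not be analytic in $\lambda$ and our continuation stops. We expect Theorem \ref{main} to hold for all ovals, including smooth ones, but we have not proved this. The collared $\Hyp$-ellipses of \cite{GR} have no light-like points, and the method does not apply to them.
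\end{remark}

\end{document}
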